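\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\fh{{\mathfrak h}}
\newcommand\bfH{{\mathbf H}}
\newcommand\CH{{\mathcal H}}
\newcommand\CO{{\mathcal O}}
\newcommand\CD{{\mathcal D}}
\newcommand\CR{{\mathcal R}}
\newcommand\CU{{\mathcal U}}
\newcommand\al{{\alpha}}
\newcommand\eu{{\mathbf{eu}}}
\newcommand\reg{{\mathsf{reg}}}
\newcommand\Irr{{\mathsf{Irr}}}
\newcommand\KZ{{\mathsf{KZ}}}
\newcommand\triv{{\mathsf{triv}}}
\newcommand\sgn{{\mathsf{sgn}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
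\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{subsection}

\begin{document}

\title[Dirac cohomology and defects]{Dirac cohomology and the defects of cyclotomic Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirac operator of a rational Cherednik algebra over a ring of formal power series, and we express the torsion in its cohomology by means of Adams operations. For the Hecke algebra of an arbitrary complex reflection group, this leads to a description of the blocks at all complex parameters and to a product formula for the Schur elements, both in terms of the characters of the group. As the main application, we prove the conjecture of Chlouveraki and Jacon that the defect is a block invariant.
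\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} The Hecke algebra of a complex reflection group $W$ is a deformation of the group algebra $\bC[W]$, see \cite{BMR}. At special values of the parameters, typically at roots of unity, it is no longer semisimple, and the irreducible representations of $W$ are distributed into blocks. A symmetrizing form on the Hecke algebra attaches a Schur element to each of these representations, and the order of vanishing of the Schur element is called the defect.

Geck \cite{Ge} showed that for finite Coxeter groups with equal parameters the defect is constant on blocks. Chlouveraki and Jacon \cite{CJ} proved the same for the cyclotomic Hecke algebras of the groups $G(l,p,n)$, and they verified it by computation for the exceptional types in which the blocks are known. They conjectured that it holds for all complex reflection groups.

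Both sides of this conjecture have been accessible only one type at a time. The blocks were determined by Lyle and Mathas \cite{LM} for $G(l,1,n)$. For exceptional groups they come from explicit calculations, see \cite{GP,GJ} for Coxeter groups and \cite{CM} for certain cases in rank two. The Schur elements are also the outcome of case-by-case calculations \cite{GP,Ma}. Moreover, their definition presupposes the symmetrizing trace conjectured by Brou\'e, Malle and Michel \cite{BMM}, which has been constructed group by group, see for example \cite{MM,BCCK}.

\subsection{} Our approach comes from Ciubotaru's Dirac operator \cite{Ci}. For a rational Cherednik algebra, this operator is a sum $\CD=\CD_x+\CD_y$ of two differentials, and $\CD^2$ is a sum of Casimir elements. In \cite{Ci}, a comparison with the Koszul complex shows that Dirac cohomology lives only where these Casimir elements cancel. In the present paper, we move the parameter along a formal line, so that the cancellation holds only modulo the coordinate $z$ of the line. The cohomology of $\CD_y$ then acquires $z$-torsion, and the formula for $\CD^2$ measures it (Proposition \ref{p:torsion}). We use this twice. For standard modules it gives the blocks. For the projective module that represents the Knizhnik--Zamolodchikov functor, it gives the Schur elements.

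\subsection{} Let $W\subset GL(\fh)$ be a complex reflection group with set of reflections $\CR$, and let $c:\CR\to\bC$ be a $W$-invariant function. We denote by $\CH_c$ the corresponding Hecke algebra (section \ref{s:hecke}). Every specialization of the generic Hecke algebra over $\bC$ is isomorphic to some $\CH_c$.

For $\sigma\in\Irr(W)$, let $N_c(\sigma)$ be the scalar by which $\Omega_c=\sum_{s\in\CR}c_s s$ acts on $\sigma$. For $k\in\bZ$, let $\psi^k$ be the virtual character $w\mapsto\tr(w^k,\fh^*)$. Set
\begin{equation}\label{e:A}
\begin{aligned}
m_k(\sigma,\mu)&=\langle\sigma\cdot\psi^k,\mu\rangle_W,\\
A_c(\sigma,\mu)&=\begin{cases} m_k(\sigma,\mu),&\text{if } k=N_c(\sigma)-N_c(\mu)\in\bZ\setminus\{0\},\\ 0,&\text{otherwise.}\end{cases}
\end{aligned}
\end{equation}
Since $m_{-k}(\mu,\sigma)=m_k(\sigma,\mu)$, the integer matrix $A_c$ is symmetric. For every $W$ and every $c$, we prove:
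\begin{itemize}
\item the blocks of $\CH_c$ are the connected components of the graph on $\Irr(W)$ whose edges are the pairs with $A_c(\sigma,\mu)\neq0$ (Theorem \ref{t:blocks});
\item the algebra $\CH_c$ has a symmetrizing form that is holomorphic in $c$ (Theorem \ref{t:symmetric}), so that defects are defined unconditionally;
\item the defect of $\sigma$ equals $\frac1{\dim\sigma}\sum_\mu A_c(\sigma,\mu)\dim\mu$ (Theorem \ref{t:defect});
\item the defect is constant on blocks (Theorem \ref{t:invariance}).
\end{itemize}
In particular, the conjecture of \cite{CJ} holds (Corollary \ref{c:CJ}). We also obtain a uniform product formula for the Schur elements (Theorem \ref{t:product}) and, for Coxeter groups, a closed formula for Lusztig's $a$-invariants (Corollary \ref{c:coxeter}). The classification of reflection groups enters only through the known freeness of the Hecke algebra \cite{Et}.

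\subsection{} Several steps have precedents. The deformed de Rham complex was used to study singular parameters in \cite{DJO,DO}, and its relation with Dirac cohomology is the subject of \cite{HW}. Our two uses of Proposition \ref{p:torsion} are analogues of Jantzen's sum formula and of Andersen's sum formula for tilting modules, cf. \cite{AK}. The passage from a sum formula to blocks follows \cite{LM}. Griffeth and Juteau \cite{GrJ} related the Schur element of the trivial representation to the Cherednik algebra. The connection in section \ref{s:form} is the system satisfied by the Dunkl kernel in both of its variables, cf. \cite{Op,FMTV}, and our use of it is close in spirit to the Picard--Lefschetz calculations in \cite{Gr}. Twisting category $\CO$ by automorphisms of $\bC$ appears in \cite{Ro}, and deducing a weight statement from a scaling automorphism is an idea familiar from the theory of formality.

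We work over $\bC$ throughout. The conjecture in \cite{BMM} also asks for a trace that is defined over $\bZ$ and has a specific normalization; we neither prove nor need this.

\section{The Dirac operator over a discrete valuation ring}

\subsection{The rational Cherednik algebra} Let $n=\dim\fh$. For $s\in\CR$, choose $\al_s\in\fh^*$ and $\al_s^\vee\in\fh$ that span the images of $1-s$. Fix the parameter $c$, and set
\[R=\bC[[z]],\qquad K=\bC((z)).\]
We write $\len$ for the length of an $R$-module.

\begin{definition}[\cite{EG}] Let $\bfH$ be the quotient of $R\otimes T(\fh\oplus\fh^*)\rtimes W$ by the relations $[x,x']=[y,y']=0$ and
\begin{equation}
[y,x]=\langle y,x\rangle-(1+z)\sum_{s\in\CR}c_s\langle y,\al_s\rangle\,\frac{x-s(x)}{\al_s}\,s,
\end{equation}
for $x,x'\in\fh^*$ and $y,y'\in\fh$.
\end{definition}

Thus $\bfH$ is the rational Cherednik algebra with parameter $(1+z)c$. Let $\{x_i\}$ and $\{y_i\}$ be dual bases of $\fh^*$ and $\fh$. The element $\eu=\sum_ix_iy_i-(1+z)\Omega_c$ commutes with $W$ and satisfies $[\eu,x]=x$, $[\eu,y]=-y$.

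\subsection{The Dirac element} We realize the spin module on $\bigwedge\fh^*$, with the natural action of $W$. Write $\varepsilon(x)$ for exterior multiplication, $\iota(y)$ for contraction, and $\deg$ for the degree operator. Define
\begin{equation}
\CD=\CD_x+\CD_y,\qquad \CD_x=\sum_ix_i\otimes\iota(y_i),\qquad \CD_y=\sum_iy_i\otimes\varepsilon(x_i).
\end{equation}
Up to normalization, this is the Dirac element of \cite{Ci}. We check the formula for its square in our conventions.

\begin{lemma}\label{l:square}
The elements $\CD_x$ and $\CD_y$ commute with the diagonal action of $W$, they square to zero, and
\[\CD^2=\eu\otimes1+1\otimes\deg+(1+z)\sum_{s\in\CR}c_s\,s\otimes s.\]
\end{lemma}

\begin{proof}
The first two claims are clear. The Clifford relations give
\[\CD^2=\sum_ix_iy_i\otimes1+\sum_{i,j}[y_j,x_i]\otimes\varepsilon(x_j)\iota(y_i).\]
The second sum equals
\[1\otimes\deg-(1+z)\sum_sc_s\,s\otimes\sum_i\varepsilon(x_i-s(x_i))\iota(y_i).\]
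The inner sum is the derivation of $\bigwedge\fh^*$ that extends $1-s$. As $1-s$ has rank one on $\fh^*$, this derivation equals $1-s$ on all of $\bigwedge\fh^*$. The formula follows.
\end{proof}

\subsection{Category $\CO$} Let $\CO_R$ be the category of finitely generated $\bfH$-modules on which $\fh$ acts locally nilpotently, and let $\CO_c$ be the subcategory of modules killed by $z$. These are highest weight categories over $R$ and $\bC$, respectively \cite{GGOR,Ro}.

For $\sigma\in\Irr(W)$, the standard module is $M(\sigma)=R\otimes S(\fh^*)\otimes\sigma$, where $\fh$ kills $\sigma$. The element $\eu$ acts in degree $j$ by $j-(1+z)N_c(\sigma)$. The costandard module $M^\vee(\sigma)$ is characterized by
\begin{equation}\label{e:costandard}
\Hom_\bfH(X,M^\vee(\sigma))=\Hom_{R[W]}(X/\fh^*X,R\otimes\sigma),\qquad X\in\CO_R.
\end{equation}
As a graded module for $S(\fh)\rtimes W$, it is $R\otimes S(\fh^*)\otimes\sigma$ with $\fh$ acting by ordinary partial derivatives. We write $M_c(\sigma)$ and $M_c^\vee(\sigma)$ for the reductions modulo $z$, and $L_c(\sigma)$ for the simple quotient of $M_c(\sigma)$.

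Every $X\in\CO_R$ is a direct sum of finitely generated $R$-modules, indexed by the generalized eigenvalues of $\eu$ modulo $z$. By Lemma \ref{l:square}, $\CD^2$ acts on $\Hom_W(\mu,X\otimes\bigwedge^\ell\fh^*)$ by $\eu+\ell+(1+z)N_c(\mu)$. Let
\[C^\ell_\mu(X)\subset\Hom_W(\mu,X\otimes{\textstyle\bigwedge^\ell}\fh^*)\]
be the summand on which $\CD^2$ is nilpotent modulo $z$. It is finitely generated over $R$, and it is an exact functor of $X$. On the other summands $\CD^2$ is invertible, and there both $\CD_x$ and $\CD_y$ are acyclic.

Let $H^\ell_\mu(X)$ be the cohomology of $(C^\bullet_\mu(X),\CD_y)$. We have
\begin{equation}
\begin{aligned}
H^0_\mu(X)&=\Hom_\bfH(M(\mu),X),\\
\overline X_\mu:=C^0_\mu(X)/\CD_xC^1_\mu(X)&=\Hom_W(\mu,X/\fh^*X).
\end{aligned}
\end{equation}
Denote by $\theta_\mu:H^0_\mu(X)\to\overline X_\mu$ the natural map. On a standard module, $\CD_x$ is the Koszul differential. On a costandard module, $\CD_y$ is the de Rham differential. Both are exact in degrees $\ell\ge1$.

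\subsection{Torsion in the cohomology} Let $A_c^+(\sigma,\mu)$ equal $A_c(\sigma,\mu)$ if $N_c(\sigma)-N_c(\mu)$ is a positive integer, and $0$ otherwise. Then
\begin{equation}\label{e:A-plus}
A_c(\sigma,\mu)=A_c^+(\sigma,\mu)+A_c^+(\mu,\sigma).
\end{equation}

\begin{proposition}\label{p:torsion}
Suppose that $X\in\CO_R$ has a filtration by standard modules in which $M(\sigma)$ occurs $n_\sigma$ times. Then $\theta_\mu$ is injective, the modules $\coker\theta_\mu$ and $H^\ell_\mu(X)$, $\ell\ge1$, have finite length, and
\begin{equation}
\len\coker\theta_\mu+\sum_{\ell\ge1}(-1)^{\ell-1}\len H^\ell_\mu(X)=\sum_\sigma n_\sigma A_c^+(\sigma,\mu).
\end{equation}
\end{proposition}

\begin{proof}
Write $C^\ell=C^\ell_\mu(X)$, $Z^\ell=\CD_xC^{\ell+1}$, and $Z^{-1}=0$. The module $X$ is free over $R\otimes S(\fh^*)$, so there are exact sequences
\begin{equation}\label{e:koszul}
0\to Z^\ell\to C^\ell\xrightarrow{\ \CD_x\ }Z^{\ell-1}\to0,\qquad\ell\ge1.
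\end{equation}
For the same reason, a standard filtration of $X$ induces a filtration of $Z^\ell$ whose quotients are the modules $Z^\ell$ attached to the standard modules. We claim that $\CD^2$ is injective on each $Z^\ell$, and that
\begin{equation}\label{e:claim}
\sum_{\ell\ge0}(-1)^\ell\len(Z^\ell/\CD^2Z^\ell)=\sum_\sigma n_\sigma A_c^+(\sigma,\mu).
\end{equation}
Both sides are additive, so we may take $X=M(\sigma)$. Put $k=N_c(\sigma)-N_c(\mu)$. If $k$ is not a positive integer, then all $Z^\ell$ vanish. If it is, then
\[C^\ell=R\otimes\Hom_W(\mu,S^{k-\ell}(\fh^*)\otimes\sigma\otimes{\textstyle\bigwedge^\ell}\fh^*),\]
and $\CD^2$ acts by the scalar $k-(1+z)k=-kz$. So the left hand side of (\ref{e:claim}) equals $\sum(-1)^\ell\rk Z^\ell$, which is $\sum(-1)^{\ell-1}\ell\rk C^\ell$ by (\ref{e:koszul}). Newton's identity
\[\sum_\ell(-1)^{\ell-1}\ell\,[{\textstyle\bigwedge^\ell}\fh^*]\,[S^{k-\ell}(\fh^*)]=\psi^k\]
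shows that this number is $m_k(\sigma,\mu)$. This proves the claim.

Now set $B^\ell=Z^\ell+\CD_yZ^{\ell-1}$. On $Z^{\ell-1}$ we have $\CD_x\CD_y=\CD^2$, which is injective. Hence the sum is direct, and $B^\bullet$ is an acyclic subcomplex of $(C^\bullet,\CD_y)$. The quotient $C^\bullet/B^\bullet$ therefore has cohomology $H^\bullet_\mu(X)$. By (\ref{e:koszul}), its terms are $\overline X_\mu$ in degree $0$ and $Z^{\ell-1}/\CD^2Z^{\ell-1}$ in degree $\ell\ge1$.

It follows that $\theta_\mu$ is injective and that $\coker\theta_\mu$ embeds into $Z^0/\CD^2Z^0$. Replacing the term of degree $0$ by $\coker\theta_\mu$, we get a complex of modules of finite length whose cohomology is $H^\ell_\mu(X)$, $\ell\ge1$. Take its Euler characteristic and use (\ref{e:claim}).
\end{proof}

\subsection{A sum formula} Let $\phi_\sigma:M(\sigma)\to M^\vee(\sigma)$ be the canonical map, which is the identity in degree $0$. By Proposition \ref{p:torsion}, the only vectors of $M(\sigma)$ killed by $\fh$ are those of degree $0$. So $\phi_\sigma$ is injective. Comparing ranks in each degree, we see that $Q(\sigma)=\coker\phi_\sigma$ is a torsion module. It is therefore an object of finite length, it has a class in $K_0(\CO_c)$, and
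\begin{equation}\label{e:Q-mod-z}
Q(\sigma)/zQ(\sigma)=M_c^\vee(\sigma)/L_c(\sigma).
\end{equation}

\begin{proposition}\label{p:sum}
In $K_0(\CO_c)$, we have $[M_c^\vee(\sigma)]=[M_c(\sigma)]$ and
\[[Q(\sigma)]=\sum_\mu A_c^+(\sigma,\mu)\,[M_c(\mu)].\]
\end{proposition}

\begin{proof}
For an object $Y$ of finite length, consider the Dirac index
\[\ind_\mu Y=\sum_\ell(-1)^\ell\len C^\ell_\mu(Y).\]
It is additive in $Y$, and it may be computed from the cohomology of either differential. Using $\CD_x$ for $M_c(\lambda)$ and $\CD_y$ for $M_c^\vee(\lambda)$, we find that both have index $\delta_{\lambda,\mu}$. The classes $[M_c(\lambda)]$ form a basis of $K_0(\CO_c)$, so $[Y]=\sum_\mu(\ind_\mu Y)[M_c(\mu)]$. This gives the first claim.

The map $\phi_\sigma$ is an isomorphism on $H^0_\mu$, and $M^\vee(\sigma)$ has no higher cohomology. Hence $H^\ell_\mu(Q(\sigma))=H^{\ell+1}_\mu(M(\sigma))$ for $\ell\ge0$. For $X=M(\sigma)$ the map $\theta_\mu$ is bijective, so Proposition \ref{p:torsion} gives $\ind_\mu Q(\sigma)=A_c^+(\sigma,\mu)$.
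\end{proof}

\section{Blocks of Hecke algebras}

\subsection{The Hecke algebra}\label{s:hecke} For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer. This is a cyclic group of order $e_H$. Let $s_H$ be its generator of determinant $\exp(2\pi i/e_H)$, let $\al_H$ be a linear form with kernel $H$, and set $\Omega_H=\sum_{s\in W_H\setminus\{1\}}c_ss$. Let $\fh^\reg$ be the complement of the hyperplanes, let $B_W=\pi_1(\fh^\reg/W)$ be the braid group, and let $T_H\in B_W$ be a positively oriented generator of the monodromy around $H$.

\begin{definition}[\cite{BMR}] The Hecke algebra $\CH_c$ is the quotient of $\bC[B_W]$ by the relations
\begin{equation}\label{e:hecke}
\prod_{\rho\in\Irr(W_H)}\Bigl(T_H-\rho(s_H)^{-1}\exp\bigl(2\pi i\,\rho(\Omega_H)/e_H\bigr)\Bigr)=0.
\end{equation}
The $R$-algebra $\CH_R$ is defined in the same way, with $c$ replaced by $(1+z)c$.
\end{definition}

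The numbers $\rho(\Omega_H)$ are subject only to $W$-invariance and to $\sum_\rho\rho(\Omega_H)=0$. So, after rescaling the $T_H$, every choice of nonzero eigenvalues has the form (\ref{e:hecke}). We call $c$ \emph{rational} if all $\rho(\Omega_H)$ lie in $\bQ$. Each $N_c(\sigma)$ is a rational linear combination of the $\rho(\Omega_H)$.

By the freeness theorem, see \cite{Et}, we have $\dim\CH_c=|W|$, and $\CH_R$ is free of rank $|W|$ over $R$.

\subsection{The Knizhnik--Zamolodchikov functor} For $\sigma\in\Irr(W)$, the equivariant connection
\begin{equation}\label{e:KZ}
d-\sum_H\Omega_H\,d\log\al_H
\end{equation}
on $\fh^\reg\times\sigma$ is flat, and its monodromy factors through $\CH_c$ \cite{BMR}. Let $\chi_\sigma$ be the character of this monodromy representation. Its values on $B_W$ are entire functions of $c$. With the parameter $(1+z)c$, the connection (\ref{e:KZ}) is the restriction of $M(\sigma)$ to $\fh^\reg$, where we let $y$ act by $\partial_y+(1+z)\sum_sc_s\langle y,\al_s\rangle\al_s^{-1}s$. This differs from the normalization in \cite{GGOR} by a local system of rank one, which only rescales the $T_H$.

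We use the following results from \cite[\S5]{GGOR} and \cite[\S5.2]{Ro}.
\begin{enumerate}
\item[(K1)] Taking monodromy over $\fh^\reg$ defines an exact functor $\KZ$ from $\CO_R$ to $\CH_R$-modules. It is represented by a projective object $P$, and $\CH_R\cong\End_\bfH(P)^{\mathsf{op}}$ as $R$-algebras. The modules $\KZ(M(\sigma))$ and $\KZ(M^\vee(\sigma))$ are free of rank $\dim\sigma$ over $R$.
\item[(K2)] The functor $\KZ$ is fully faithful on projective objects, and it induces a bijection between the blocks of $\CO_c$ and those of $\CH_c$.
\item[(K3)] The module $P/zP$ is injective in $\CO_c$. In particular, it has a filtration by costandard modules.
\end{enumerate}
By (K1) and reciprocity, $M(\sigma)$ occurs $\dim\sigma$ times in a standard filtration of $P$. No difference $(1+z)(N_c(\sigma)-N_c(\mu))$ is a nonzero integer, so category $\CO$ over $K$ is semisimple. Thus $K\otimes_R\CH_R$ is split semisimple, and its irreducible characters are the $\chi_\sigma$.

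The blocks of $\CH_c$ lift uniquely to $\CH_R$. We say that $\sigma$ lies in a given block if $\chi_\sigma$ does.

\begin{theorem}\label{t:blocks}
Two representations $\sigma,\mu\in\Irr(W)$ lie in the same block of $\CH_c$ if and only if there is a sequence $\sigma=\sigma_0,\sigma_1,\dots,\sigma_r=\mu$ with $A_c(\sigma_{j-1},\sigma_j)\neq0$ for all $j$.
\end{theorem}

\begin{proof}
By (K2), we may work with the blocks of $\CO_c$. Write $\sigma\sim\mu$ if there is a sequence as in the statement.

By (\ref{e:Q-mod-z}), all composition factors of $Q(\sigma)$ lie in the block of $\sigma$. The basis $\{[M_c(\mu)]\}$ of $K_0(\CO_c)$ is compatible with the decomposition into blocks. So, by Proposition \ref{p:sum}, $\mu$ lies in the block of $\sigma$ whenever $A_c^+(\sigma,\mu)\neq0$.

For the converse, note that standard and costandard modules have the same classes. By reciprocity, the blocks are therefore generated by the relation $[M_c(\sigma):L_c(\lambda)]\neq0$. Suppose that this relation holds and that $\lambda\neq\sigma$. Then $N_c(\sigma)-N_c(\lambda)$ is a positive integer, and we show by induction on it that $\sigma\sim\lambda$. By (\ref{e:Q-mod-z}), $L_c(\lambda)$ is a composition factor of $Q(\sigma)$. Proposition \ref{p:sum} then provides $\mu$ such that $A_c^+(\sigma,\mu)\neq0$ and $[M_c(\mu):L_c(\lambda)]\neq0$. We have $\sigma\sim\mu$. Either $\mu=\lambda$, or $\mu\sim\lambda$ by the induction hypothesis.
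\end{proof}

\section{A symmetrizing form}\label{s:form}

Recall that a linear form $\tau$ on an algebra is symmetrizing if the pairing $(a,b)\mapsto\tau(ab)$ is symmetric and perfect. In this section $c$ varies, and we construct such a form on $\CH_c$.

\subsection{A connection in two variables} Let $E=\bC[W]$, with basis $\{[w]\}$. On the trivial bundle with fibre $E$ over $\fh^\reg\times\fh^{*\reg}$, with coordinates $(p,\xi)$, consider the connection
\begin{equation}
\nabla=d-dF-\Theta.
\end{equation}
Here $F$ is the diagonal matrix with entries $F_w=\langle p,w\xi\rangle$, and
\[\Theta\,[w]=\sum_{s\in\CR}c_s\Bigl(d\log\langle p,\al_s\rangle\,[sw]+d\log\langle\al_s^\vee,\xi\rangle\,[ws]\Bigr).\]
The matrix $\Theta$ has zero diagonal. The connection is equivariant for $W\times W$, where $(g,h)$ sends $(p,\xi)$ to $(gp,h\xi)$ and $[w]$ to $[gwh^{-1}]$.

\begin{lemma}\label{l:flat}
The connection $\nabla$ is flat. Its monodromy in the variable $p$ factors through $\CH_c$. After the substitution $\xi\mapsto-\xi$, its dual is the connection of the same form with parameter $s\mapsto-c_{s^{-1}}$.
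\end{lemma}

\begin{proof}
The two halves of $\Theta$ define flat connections of type (\ref{e:KZ}), and their matrices commute with each other. So $\Theta\wedge\Theta=0$. The function $F_{sw}-F_w$ is a constant multiple of $\langle p,\al_s\rangle\langle w^{-1}\al_s^\vee,\xi\rangle$. Hence the only nonzero entries of $\Theta$ are
\[\Theta_{sw,w}=c_s\,d\log(F_{sw}-F_w).\]
This shows that $dF\wedge\Theta+\Theta\wedge dF=0$, and it also gives the last claim.

In the variable $p$, the connection has a logarithmic pole along $H$, whose residue is left multiplication by $\Omega_H$. For generic $c$, the monodromy of $T_H$ is therefore conjugate to $s_H^{-1}\exp(2\pi i\,\Omega_H/e_H)$, and it satisfies (\ref{e:hecke}). By continuity, it does so for all $c$.
\end{proof}

\subsection{Recessive sections} For $w\in W$, let $\CU_w$ be the open set of triples $(p,\xi,\eta)$ in $\fh^\reg\times\fh^{*\reg}\times\fh^{*\reg}$ such that $\xi+r\eta$ is regular for all $r\ge0$, and
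\[\delta:=\min_{w'\neq w}\re\langle p,w'\eta-w\eta\rangle>0.\]

\begin{lemma}\label{l:recessive}
For $(p,\xi,\eta)\in\CU_w$, there is a unique vector $\Phi_w(p,\xi,\eta)\in E$ whose parallel transport $\Phi(r)$ along the ray $(p,\xi+r\eta)$ satisfies
\[\Psi(r):=\exp(-F_w(p,\xi+r\eta))\,\Phi(r)\longrightarrow[w]\quad\text{as }r\to\infty.\]
It is holomorphic in $(c,p,\xi,\eta)$, and it has the following properties:
\begin{enumerate}
\item $\Phi_w$ is flat for the pull-back of $\nabla$ under $(p,\xi,\eta)\mapsto(p,\xi)$;
\item $\exp(-F_w(tp,\xi))\,\Phi_w(tp,\xi,\eta)\to[w]$ as $t\to+\infty$;
\item $(g,h)\cdot\Phi_w(p,\xi,\eta)=\Phi_{gwh^{-1}}(gp,h\xi,h\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation along the ray is $\Psi'=(\kappa+G(r))\Psi$. Here $\kappa$ is the diagonal matrix with entries $\langle p,w'\eta-w\eta\rangle$. The matrix $G(r)$ has zero diagonal, does not depend on $p$, and satisfies $|G(r)|\le C/(1+r)$, locally uniformly in the parameters. Write $\Psi=\Psi_w[w]+\Psi^\perp$, and consider the integral equation
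\begin{equation}\label{e:volterra}
\Psi=[w]+J\Psi,\qquad (J\Psi)(r)=-\int_r^\infty\exp(\kappa(r-r'))\,G(r')\Psi(r')\,dr'.
\end{equation}
Choose $r_0\ge0$ such that $\Lambda=\sqrt{\delta(1+r_0)}\ge1$, and use the norm
\[\|\Psi\|=\sup_{r\ge r_0}\Bigl(|\Psi_w(r)|+\Lambda\,\frac{1+r}{1+r_0}\,|\Psi^\perp(r)|\Bigr).\]
We have $|(J\Psi)^\perp(r)|\le C\|\Psi\|/(\delta(1+r))$. Since $G$ has zero diagonal, $(J\Psi)_w$ involves only $\Psi^\perp$, and $|(J\Psi)_w(r)|\le C\|\Psi\|/\Lambda$. Thus $\|J\|\le2C/\Lambda$.

For large $r_0$, equation (\ref{e:volterra}) therefore has a unique solution. It is holomorphic in the parameters, it satisfies $\Psi^\perp=O(1/r)$ and $\Psi_w=1+O(1/r)$ locally uniformly, and it extends to $r\ge0$ by the differential equation. Replacing $p$ by $tp$ multiplies $\delta$ by $t$. For large $t$ we may thus take $r_0=0$, and (2) follows.

Conversely, let $\Psi$ be any bounded solution of the differential equation. Integrating from infinity shows that $\Psi^\perp=O(1/r)$. Then $\Psi_w$ has a limit $a$, and $\Psi=a[w]+J\Psi$. So a bounded solution is determined by $\lim\Psi_w$. This proves uniqueness, and hence (3).

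For (1), regard $\Phi$ as a function on $\CU_w\times[0,\infty)$, and pull back $\nabla$ under the map to $(p,\xi+r\eta)$. Let $Y$ be a constant vector field on $\CU_w$. By flatness, $\nabla_Y\Phi$ is parallel along the ray, and
\[\exp(-F_w)\nabla_Y\Phi=Y\Psi-Y(F-F_w)\,\Psi-\Theta(Y)\Psi.\]
The first term tends to $0$ by the Cauchy estimates. The diagonal matrix $Y(F-F_w)$ is $O(r)$ and kills $[w]$. The matrix $\Theta(Y)$ is bounded and has zero diagonal. So the right hand side is bounded, and its $[w]$-coefficient tends to $0$. Hence it vanishes.
\end{proof}

\subsection{The trace} Fix a $W$-invariant Hermitian inner product on $\fh$, and let $p\mapsto\bar p$ be the associated antilinear isomorphism $\fh\to\fh^*$.

\begin{theorem}\label{t:symmetric}
For every $c$, the algebra $\CH_c$ has a symmetrizing form $\tau_c$, such that $\tau_c(b)$ is an entire function of $c$ for each $b\in B_W$.
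\end{theorem}

\begin{proof}
The flat sections of $\nabla$ form a local system on $\fh^\reg/W\times\fh^{*\reg}/W$. Its fibre $E$ at a base point $(p,-\bar p)$ carries commuting actions of $B_W$ and of $B_W'=\pi_1(\fh^{*\reg}/W)$. The equivariant map $p\mapsto-\bar p$ induces an isomorphism $b\mapsto b'$ from $B_W$ to $B_W'$.

Put $\eta_w=-w^{-1}\bar p$. As $p$ has trivial stabilizer, the Cauchy--Schwarz inequality shows that $(p,\eta_w,\eta_w)\in\CU_w$. Define $v=\Phi_1(p,-\bar p,-\bar p)$. By Lemma \ref{l:recessive}(1) and (3), $v$ is a flat and $W$-invariant section along the graph of $p\mapsto-\bar p$. Hence
\begin{equation}\label{e:central}
bb'v=v,\qquad b\in B_W.
\end{equation}

We claim that $v$ generates $E$ under $B_W'$. For generic $\xi$, we have $(p,\xi,\eta_w)\in\CU_w$ for all $w$. By Lemma \ref{l:recessive}(2), the vectors $\Phi_w(tp,\xi,\eta_w)$, $w\in W$, are linearly independent for large $t$. They are flat in $t$, so they are independent for $t=1$ as well. Next, we can move $\xi$ to $\eta_w$ inside $\CU_w$, keeping the other two entries fixed: go to $\xi+r\eta_w$ with $r$ large, then straight to $r\eta_w$, and then to $\eta_w$. So $\Phi_w(p,\xi,\eta_w)$ is a parallel transport, in the second variable, of
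\[\Phi_w(p,\eta_w,\eta_w)=(1,w^{-1})\cdot v.\]
The claim follows. By (\ref{e:central}), $v$ also generates $E$ under $B_W$. Since $\dim\CH_c=|W|=\dim E$, Lemma \ref{l:flat} shows that $h\mapsto hv$ is an isomorphism $\CH_c\to E$.

By the last part of Lemma \ref{l:flat}, the same construction applies to the dual connection. It gives a flat invariant section along the graph of $p\mapsto\bar p$, which generates the dual fibre. Transport this section along the equivariant homotopy $(p,\exp(it)\bar p)$, $0\le t\le\pi$. We obtain $f\in E^*$ such that $f\circ bb'=f$ for all $b\in B_W$, and such that the forms $f\circ b$ span $E^*$.

Set $\tau_c(h)=f(hv)$. For $a,b\in B_W$, we have
\[\tau_c(ab)=f(ab'^{-1}v)=f(b'^{-1}av)=f(bav)=\tau_c(ba).\]
If $\tau_c(ah)=0$ for all $a\in B_W$, then $hv=0$, and so $h=0$. Thus $\tau_c$ is symmetrizing. Finally, $v$, $f$ and the monodromy are all holomorphic in $c$.
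\end{proof}

\section{Applications: defects, Schur elements}

\subsection{The defect} Fix $c$ again. The Taylor expansion of $\tau_{(1+z)c}$ is a trace on $\CH_R$. It is symmetrizing because it is so modulo $z$.

If $\tau$ is any symmetrizing form on $\CH_R$, then
\begin{equation}
\tau=\sum_\sigma\chi_\sigma/s_\sigma
\end{equation}
for certain nonzero $s_\sigma\in R$, the Schur elements \cite[\S7.2]{GP}. Every other symmetrizing form is $h\mapsto\tau(gh)$ for a central unit $g$. This changes each $s_\sigma$ by a unit of $R$, so the following definition does not depend on $\tau$.

\begin{definition}
The defect $\df_c(\sigma)$ is the order of vanishing of $s_\sigma$ at $z=0$.
\end{definition}

\begin{theorem}\label{t:defect}
For every $\sigma\in\Irr(W)$,
\begin{equation}\label{e:defect}
\df_c(\sigma)=\frac1{\dim\sigma}\sum_{\mu\in\Irr(W)}A_c(\sigma,\mu)\dim\mu.
\end{equation}
\end{theorem}

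\begin{proof}
Let $S=\KZ(M(\sigma))=\Hom_\bfH(P,M(\sigma))$. Composition defines a pairing
\[S\times\Hom_\bfH(M(\sigma),P)\to\End_\bfH(M(\sigma))=R,\]
and hence a map $\beta:S\to\Hom_\bfH(M(\sigma),P)^*$, where $*$ denotes the $R$-dual. We compute $\len\coker\beta$ in two ways.

Applying (K2) to a projective presentation of $M(\sigma)$, we get
\[\Hom_\bfH(M(\sigma),P)=\Hom_{\CH_R}(S,\CH_R).\]
Since $\tau$ is symmetrizing, $g\mapsto\tau\circ g$ identifies this module with $S^*$. Given $g$, Schur's lemma provides a linear form $\lambda$ on $S$ such that $g(u)u'=\lambda(u')u$ for all $u,u'\in S$. The pairing of $u$ with $g$ is then $\lambda(u)$. On the other hand, $g(u)$ lies in the simple factor of $K\otimes_R\CH_R$ attached to $\sigma$, so
\[\tau(g(u))=\chi_\sigma(g(u))/s_\sigma=\lambda(u)/s_\sigma.\]
Thus $\beta$ is $s_\sigma$ times an isomorphism, and $\len\coker\beta=\df_c(\sigma)\dim\sigma$.

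For the second computation, we use (\ref{e:costandard}) to factor $\beta$ as
\[\Hom_\bfH(P,M(\sigma))\xrightarrow{\ \phi_\sigma\ }\Hom_\bfH(P,M^\vee(\sigma))=(\overline P_\sigma)^*\xrightarrow{\ \theta_\sigma^*\ }H^0_\sigma(P)^*.\]
Both maps are injective. The cokernel of the first one is $\KZ(Q(\sigma))$. By Proposition \ref{p:sum}, it has length $\sum_\mu A_c^+(\sigma,\mu)\dim\mu$.

By (K3), $H^\ell_\sigma(P/zP)=0$ for $\ell\ge1$, so $H^\ell_\sigma(P)=0$ for $\ell\ge1$ by Nakayama's lemma. Proposition \ref{p:torsion} with $X=P$ now shows that the cokernel of the second map has length $\sum_\mu A_c^+(\mu,\sigma)\dim\mu$. Add the two lengths and use (\ref{e:A-plus}).
\end{proof}

\subsection{Invariance of the defect} The Cherednik algebra depends algebraically on $z$, while the Hecke algebra depends algebraically on $\exp(2\pi iz)$. We play these two structures against each other.

\begin{lemma}\label{l:scaling}
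Suppose that $c$ is rational. There exist an integer $m\ge1$ and a ring automorphism $\Xi$ of $\CH_R$ that acts on $R$ by $f(z)\mapsto f(2^mz)$, and that fixes every central idempotent of $K\otimes_R\CH_R$.
\end{lemma}

\begin{proof}
Since $2\pi i$ is transcendental, there is a field automorphism $\gamma$ of $\bC$ that fixes $\overline\bQ$ pointwise and sends $2\pi i$ to $4\pi i$. Define two automorphisms of $R$ by
\[\gamma_1\Bigl(\sum a_jz^j\Bigr)=\sum\gamma(a_j)z^j,\qquad\gamma_2\Bigl(\sum a_jz^j\Bigr)=\sum\gamma(a_j)2^{-j}z^j.\]

The reflection representation, the irreducible representations of $W$, and the numbers $c_s$ are defined over $\overline\bQ$. So $\gamma_1$ extends to a ring automorphism of $\bfH$, and twisting by it preserves the isomorphism class of each $M(\sigma)$. The twist therefore preserves each $L_c(\sigma)$ and its projective cover in $\CO_R$. As $P$ is a direct sum of such covers, it is isomorphic to its twist. By (K1), we obtain a ring automorphism $\Gamma_1$ of $\CH_R$ that extends $\gamma_1$. It fixes the central idempotents over $K$, because these are the projections onto the isotypic components of $K\otimes_RP$.

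The eigenvalues in the relations (\ref{e:hecke}) for $\CH_R$ have the form $\zeta\exp(2\pi i\,rz)$, where $\zeta$ is a root of unity and $r\in\bQ$. They are fixed by $\gamma_2$. So $\gamma_2$ extends to a ring automorphism $\Gamma_2$ of $\CH_R$ that fixes the image of $B_W$. Some power $\Gamma_2^m$ fixes the finitely many central idempotents over $K$. Take $\Xi=\Gamma_1^m\Gamma_2^{-m}$.
\end{proof}

\begin{theorem}\label{t:invariance}
If $\sigma$ and $\mu$ lie in the same block of $\CH_c$, then $\df_c(\sigma)=\df_c(\mu)$.
\end{theorem}

\begin{proof}
We first reduce to rational $c$. Consider the affine subspace of parameters on which every difference $N(\sigma')-N(\mu')$ that is an integer at $c$ keeps its value. This subspace is defined over $\bQ$. Each of the remaining differences is either constant on it, with a value outside $\bZ$, or nonconstant. So the subspace has a rational point $c'$ at which none of the remaining differences is an integer. Then $A_{c'}=A_c$. By Theorems \ref{t:blocks} and \ref{t:defect}, the parameters $c$ and $c'$ give the same blocks and the same defects.

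Assume now that $c$ is rational, and let $\Xi$ be as in Lemma \ref{l:scaling}. It preserves each simple factor of $K\otimes_R\CH_R$, and $\chi_\sigma$ is the matrix trace on such a factor. Hence $\Xi^{-1}\circ\chi_\sigma\circ\Xi=\chi_\sigma$. So if $\tau$ is a symmetrizing form on $\CH_R$, then
\[\tau'=\Xi^{-1}\circ\tau\circ\Xi=\sum_\sigma\chi_\sigma/s_\sigma(2^{-m}z)\]
is another one. Write $\tau'(h)=\tau(gh)$ with $g$ in the center of $\CH_R$. The element $g$ acts in the representation with character $\chi_\sigma$ by the scalar
\[s_\sigma(z)/s_\sigma(2^{-m}z)\equiv2^{m\df_c(\sigma)}\pmod z.\]
Central characters in the same block are congruent modulo $z$, and the claim follows.
\end{proof}

Let us compare with the setting of \cite{CJ}. A cyclotomic Hecke algebra is defined over Laurent polynomials in a variable $y$, by relations
\[\prod_{j=0}^{e_H-1}\bigl(T_H-\exp(2\pi ij/e_H)\,y^{r_{H,j}}\bigr)=0,\qquad r_{H,j}\in\bZ.\]
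Its Schur elements $s_\sigma(y)$ are taken with respect to the trace of \cite{BMM}. For a root of unity $y_0$, the defect of $\sigma$ is the multiplicity in $s_\sigma(y)$ of the minimal polynomial of $y_0$, that is, the order of vanishing at $y_0$.

\begin{corollary}\label{c:CJ}
For every cyclotomic Hecke algebra of a complex reflection group and every root of unity $y_0$, the defect is constant on the blocks of the specialization at $y=y_0$.
\end{corollary}

\begin{proof}
Write $y_0=\exp(2\pi i\vartheta)$ with $\vartheta\in\bQ\setminus\{0\}$, and substitute $y=\exp(2\pi i\vartheta(1+z))$. Then $z$ is a local coordinate at $y_0$. After rescaling the $T_H$ by units of $R$, the algebra becomes $\CH_R$ for a rational parameter $c$. The defect does not depend on the symmetrizing form, so Theorem \ref{t:invariance} applies.
\end{proof}

\subsection{A product formula} We now let $c$ vary. Let $\{b_j\}$ be a basis of $\CH_c$ and let $\{b_j^\vee\}$ be the dual basis with respect to $\tau_c$. The Schur element is
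\[s_\sigma(c)=\frac1{\dim\sigma}\sum_j\chi_\sigma(b_j)\chi_\sigma(b_j^\vee),\]
see \cite[\S7.2]{GP}. Locally in $c$ we may choose the $b_j$ in $B_W$, so $s_\sigma$ is an entire function. Let $d$ be the exponent of the group $W$, and define
\begin{equation}\label{e:Pi}
\Pi_\sigma(c)=\prod_{k=1}^{d-1}\ \prod_{\mu\in\Irr(W)}\left(\frac{\sin\frac\pi d\bigl(k-N_c(\sigma)+N_c(\mu)\bigr)}{\sin\frac{\pi k}d}\right)^{m_k(\sigma,\mu)\dim\mu}.
\end{equation}

\begin{theorem}\label{t:product}
The function $s_\sigma(c)^{\dim\sigma}/\Pi_\sigma(c)$ is entire and has no zeros. The same holds for the Schur elements of any family of symmetrizing forms on the $\CH_c$ that is holomorphic in $c$.
\end{theorem}

\begin{proof}
Fix $c$ and restrict to the line $(1+z)c$. The sine indexed by $(k,\mu)$ vanishes at $z=0$ exactly when $N_c(\sigma)-N_c(\mu)$ is an integer congruent to $k$ modulo $d$, and then the zero is simple. The number $m_k(\sigma,\mu)$ depends only on $k$ modulo $d$, and $m_0(\sigma,\mu)=0$ for $\mu\neq\sigma$. So $\Pi_\sigma$ has order $\sum_\mu A_c(\sigma,\mu)\dim\mu$ at $z=0$. By Theorem \ref{t:defect}, the quotient has order $0$ on this line.

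This holds for every $c$. If the divisor of the quotient were nonzero, we would get a contradiction by taking for $c$ a general point of one of its components.
\end{proof}

\subsection{Coxeter groups} Suppose that $W$ is a finite Coxeter group, and put $v_s=\exp(\pi ic_s)$. Relation (\ref{e:hecke}) becomes $(T_s-v_s)(T_s+v_s^{-1})=0$. In this subsection we use the standard trace, given by $\tau(T_w)=\delta_{w,1}$. Its Schur elements are Laurent polynomials in the $v_s$. They satisfy $s_\sigma(0)=|W|/\dim\sigma$, and $\exp(-\pi iN_c(\sigma))s_\sigma(c)$ is an even function of $c$, see \cite[\S\S9.3--9.4]{GP}.

If $L:\CR\to\bZ_{\ge0}$ is $W$-invariant and $v_s=v^{L(s)}$, then Lusztig's invariant $a_L(\sigma)$ is defined by the condition that the lowest power of $v$ in $s_\sigma$ is $v^{-2a_L(\sigma)}$. Let $\varphi$ be the class function $w\mapsto\dim\fh^w$.

\begin{corollary}\label{c:coxeter}
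For a finite Coxeter group with arbitrary parameters, we have
\begin{align}
s_\sigma(c)^{\dim\sigma}&=\Bigl(\frac{|W|}{\dim\sigma}\exp(\pi iN_c(\sigma))\Bigr)^{\dim\sigma}\,\Pi_\sigma(c),\label{e:generic}\\
a_L(\sigma)&=\sum_\mu\frac{\dim\mu}{\dim\sigma}\,\langle\sigma\cdot\varphi,\mu\rangle_W\,\max\{0,N_L(\mu)-N_L(\sigma)\}.\label{e:a}
\end{align}
\end{corollary}

\begin{proof}
The quotient in Theorem \ref{t:product} is a rational function in suitable roots of the $v_s$, and it has neither zeros nor poles on the torus. So it is a constant times a monomial. As $W$ is real, we have $m_{d-k}=m_k$, and $\Pi_\sigma$ is an even function of $c$. This determines the monomial. The constant is found by setting $c=0$.

Put $x_\mu=N_L(\sigma)-N_L(\mu)$. The lowest power of $v$ in the sine indexed by $(k,\mu)$ is $v^{-|x_\mu|/d}$, and $\varphi=\frac1d\sum_{k=0}^{d-1}\psi^k$. So (\ref{e:generic}) gives
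\[2a_L(\sigma)=-N_L(\sigma)+\sum_\mu\frac{\dim\mu}{\dim\sigma}\langle\sigma\cdot\varphi,\mu\rangle_W\,|x_\mu|.\]
The function $\varphi$ equals $n$ at the identity and $n-1$ on reflections. Hence the same sum with $x_\mu$ in place of $|x_\mu|$ equals $nN_L(\sigma)-(n-1)N_L(\sigma)=N_L(\sigma)$. Formula (\ref{e:a}) follows.
\end{proof}

\begin{example}
Let $W$ be of type $B_2$, with parameters $c_1,c_2$, and let $\sigma=\fh$. Then $d=4$ and $N_c(\fh)=0$. We have $\fh\cdot\psi^2=2\fh$, while $\fh\cdot\psi^1=\fh\cdot\psi^3$ is the sum of the four linear characters, for which $N_c=\pm2c_1\pm2c_2$. Formula (\ref{e:generic}) returns the familiar value
\[s_\fh=4\cos\pi(c_1+c_2)\,\cos\pi(c_1-c_2).\]
At $c_1=c_2=\frac14$, the nonzero entries of $A_c$ are, up to symmetry,
\[A_c(\triv,\fh)=A_c(\fh,\sgn)=1,\qquad A_c(\triv,\sgn)=-1.\]
So $\{\triv,\fh,\sgn\}$ is the only block with more than one element. By (\ref{e:defect}), its members have defects $2-1$, $\frac12(1+1)$ and $2-1$, all equal to $1$.
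\end{example}

\end{document}
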